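\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\len}{\mathrm{len}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Nv}{\mathbf{N}v}

\begin{document}

\title{Rigidity of abelian surfaces, and $R=\T$ for $\GL_2$ over fields of mixed signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an $R=\T$ theorem for general modular elliptic curves over a quadratic extension of a totally real field, of any signature, at a set of primes of positive density. No conjecture on torsion classes is assumed. The theorem follows from the vanishing of the adjoint Selmer group of a general abelian surface over a totally real field. To prove this we replace the patching of complexes by a first-order count, which needs Galois representations in only one degree of cohomology.
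\end{abstract}

\section{Introduction}

Let $F$ be a number field with $r$ complex places. By patching complexes of length $r$, Calegari--Geraghty \cite{CG} and Hansen \cite{Han} showed that the map $\phi_\m:R^{\min}_{\overline\rho}\to\T_\m$ from a minimal deformation ring to a Hecke algebra for $\GL_2/F$ is an isomorphism. Their theorems are conditional on \cite[Conjecture 3.1]{Han} or a variant of it. This asks for Galois representations attached to torsion classes in every degree, and for a vanishing theorem. Over CM fields enough is now known to draw unconditional conclusions, among them the vanishing of adjoint Selmer groups \cite{AHTW}. Over fields which are neither CM nor totally real the conjecture is open.

Here we reach the conclusion of \cite[Theorem 1.1]{Han} without the conjecture, for a class of such fields in which $r$ is unbounded. Let $F_0$ be a totally real field and $A/F_0$ a polarized abelian surface. We call $A$ \emph{general} in either of two cases:
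\begin{itemize}
\item $\mathrm{End}(A_{\overline\Q})=\Z$. We then put $\mathcal G_p=\GSp_4(\F_p)$.
\item $A=\mathrm{Res}_{F/F_0}E$, where $F/F_0$ is \emph{any} quadratic extension and $E/F$ is an elliptic curve without complex multiplication which is not isogenous over $\overline\Q$ to its conjugate. We then let $\mathcal G_p\subset\GSp_4(\F_p)$ be the stabilizer of a decomposition into two orthogonal planes.
\end{itemize}
We call a prime $p\geq5$ \emph{good} for $A$ if it has the following properties:
\begin{itemize}
\item $p$ splits completely in $F_0$ and does not divide the degree of the polarization,
\item $G_{F_0}$ acts on $A[p]$ with image $\mathcal G_p$,
\item at each $v|p$, $A$ has good ordinary reduction, and the two unit eigenvalues $\alpha_v,\beta_v$ of Frobenius are distinct in $\overline\F_p$.
\end{itemize}
The good primes have density one among the primes which split completely in $F_0$ (Lemma 2.1.3). A deformation of $E[p]$ or $A[p]$ is \emph{ordinary} if at each place above $p$ it has a free unramified quotient of half its rank.

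\medskip
\textbf{Theorem 1.1.} \emph{Let $F$ be any quadratic extension of a totally real field $F_0$, and let $E/F$ be an elliptic curve as above.}
\begin{description}
\item[i.] \emph{If $p$ is good for $\mathrm{Res}_{F/F_0}E$, then $H^1_{\mathrm f}(F,\mathrm{ad}^0V_pE)=0$.}
\item[ii.] \emph{Fix a finite set $S$ of places containing those of bad reduction. Let $R_{S,p}$ be the universal ring for ordinary deformations of $E[p]$ with cyclotomic determinant which are unramified outside $S$ and $p$. Then $R_{S,p}=\Z_p$ for a set of primes $p$ of positive density.}
\item[iii.] \emph{Suppose $E$ is modular, and let $Y$ be the locally symmetric space for $\GL_2/F$ whose level is the conductor of $E$. For a set of primes $p$ of positive density, $\phi_\m:R^{\min}_{E[p]}\to\T_\m$ exists and is an isomorphism, and $H^{[F:\Q]}(Y,\Z_p)_\m$ is free over $\T_\m$.}
\end{description}
In part iii.\ the determinant is fixed. The theorem applies, for instance, to $F=\Q(2^{1/4})$. We deduce it from the following case of the Bloch--Kato conjecture, in which $\mathrm{ad}^0V_pA=\mathfrak{sp}(V_pA)=(\mathrm{Sym}^2V_pA)(-1)$.

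\medskip
\textbf{Theorem 1.2.} \emph{Let $A$ be a general abelian surface over a totally real field $F_0$.}
\begin{description}
\item[i.] \emph{If $p$ is good for $A$, then $H^1_{\mathrm f}(F_0,\mathrm{ad}^0V_pA)=0$.}
\item[ii.] \emph{Fix a finite set $S$ of places containing those of bad reduction. For a set of primes $p$ of positive density, $\Z_p$ is the universal ring for ordinary symplectic deformations of $A[p]$ with cyclotomic multiplier which are unramified outside $S$ and $p$.}
\end{description}

The closest earlier result is that of Calegari, Geraghty and Harris \cite[Appendix]{CG2}. They prove the vanishing in i., under further hypotheses, when $F_0=\Q$ and $A$ is assumed to be modular over $\Q$. Theorem 1.2 assumes no modularity, so it is new even over $\Q$, where it covers every general abelian surface at a density one set of primes. Boxer, Calegari, Gee and Pilloni \cite{BCGP} proved that $A$ becomes modular over some totally real field $L$, and this is our starting point. Like their theorem, ours depends on Arthur's classification for $\GSp_4$ \cite{GT}.

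The difficulty is that over $L$ the eigenvalues of $A$ occur in the coherent cohomology of a Hilbert--Siegel variety $X$ in all degrees from $0$ to $d=[L:\Q]$. The height-amplitude theorem of \cite{Han} would require Galois representations, with the right behavior at $p$, in each of these degrees. We use only degree zero. What replaces the other degrees is the fact that the multiplicity in $H^1$ is exactly $d$ times the multiplicity in $H^0$.

Here is the argument, ignoring bounded powers of $p$. Let $f$ be a weight two form attached to $A$, and choose $q$ Taylor--Wiles primes. They give a cover with group $\Delta\simeq(\Z/p^n)^{2q}$. For each $\eta:\Delta\to\Z/p^n$ we try to deform $f$ to a form with nebentypus $1+\epsilon\eta$. The obstruction is linear in $\eta$ and lies in a piece of $H^1$ of rank $d$, so it vanishes on a module of rank at least $2q-d$. Each unobstructed $\eta$ yields a Galois cohomology class whose ramification at the auxiliary primes is $\eta$. This class is ordinary at $p$, because the two ordinary $p$-stabilizations of $f$ each contribute an unramified quotient. On the other hand the relaxed Selmer group has rank at most $2q+3d-4d=2q-d$. So no class in it is unramified at all the auxiliary primes, and this is the theorem.

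We fall short of an arbitrary number field, and we do not prove \cite[Conjecture 3.1]{Han}. The sets of primes in parts ii.\ and iii.\ are not explicit, and at those primes $\T_\m=\Z_p$. For a complex cubic field the restriction of scalars of $E$ has Hodge--Tate weights of multiplicity three, and there is no coherent cohomology to work with.

\subsection*{Sources of the method}

The idea of matching a defect in Galois cohomology with the spread of cohomology over several degrees is from \cite{CG,Han}. The use of two $p$-stabilizations is the doubling argument of \cite{CG,CG2}. Our obstruction map is a derived diamond operator, in the spirit of \cite{Ven}. Working near a classical point up to bounded torsion follows \cite{KT,NT}. Bounding a Selmer group by a direct count at finite level goes back to Wiles; see \cite{KP} for a recent treatment.

\section{Galois cohomology}

\subsection{The Selmer group}

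In this section $L$ is a totally real field of degree $d$, $A/L$ is general, and $p$ is good for $A$. Let $\cO$ be the ring of integers in a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k\supset\F_{p^4}$. For an $\cO$-module $M$ put $M_n=M/p^nM$. We normalize length so that $\len\cO_n=n$.

Let $\rho$ be the representation of $G_L$ on $T=T_pA\otimes\cO$, and let $\g=\mathfrak{sp}(T)$. The trace form makes $\g$ self-dual. Frobenius elements are arithmetic. For $v|p$ we have the connected-\'etale sequence
\[0\to T^0_v\to T\to T_v^{\mathrm{et}}\to0.\]
Here $T_v^0$ is Lagrangian, and $\Frob_v$ has eigenvalues $\alpha_v,\beta_v$ on the unramified module $T^{\mathrm{et}}_v$. Let $\fu_v\subset\g$ consist of the elements which map $T$ into $T_v^0$ and kill $T^0_v$. Then $\fu_v\simeq(\mathrm{Sym}^2T_v^{\mathrm{et}})^\vee(1)$. Put
\[\mathcal L_{v,m}=\ker\left(H^1(G_v,\g_m)\to H^1(I_v,(\g/\fu_v)_m)\right).\]
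Fix a finite set $S$ of finite places not dividing $p$ which contains the places of bad reduction. For a further finite set of places $Q$, let $\Sel_{m,Q}\subset H^1(L,\g_m)$ consist of the classes which are unramified outside $S$, $Q$ and $p$, and lie in $\mathcal L_{v,m}$ for all $v|p$.

\medskip
\textbf{Lemma 2.1.1.} \emph{Let $v|p$ and let $c$ be a cocycle on $G_v$ with values in $\g_m$. Suppose $(1+\epsilon c)\rho$ has an unramified quotient which is free of rank two over $\cO_m[\epsilon]$. Then $[c]\in\mathcal L_{v,m}$.}

\emph{Proof.} Let $M$ be the kernel of the quotient map. Inertia acts on $T_v^0$ by $\cyc$, which is nontrivial modulo $\varpi$, so $M$ is a free summand lifting $T^0_{v,m}$. The pairing $\wedge^2M\to\cO_m[\epsilon](1)$ vanishes, because inertia acts residually by $\cyc^2$ on the source and by $\cyc$ on the target. Thus $M$ is Lagrangian, and after changing $c$ by a coboundary we have $M=T^0_{v,m}[\epsilon]$. Then $c(I_v)$ preserves $T^0_{v,m}$ and acts as zero on the quotient. By duality it lies in $\fu_{v,m}$. $\square$

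\medskip
\textbf{Lemma 2.1.2.} \emph{Let $v$ be a finite place. Then $\mathrm{Hom}_{G_v}(V_pA,V_pA(1))=0$ if $v\nmid p$, and $\mathrm{Hom}_{G_v}(A[p],A[p](1))=0$ for all but finitely many $p$.}

\emph{Proof.} We may extend $L_v$ so that $A$ is semistable. A Frobenius lift splits $V=V_pA$ as $V_0\oplus V_1\oplus V_2$, with eigenvalues of absolute value $\Nv^{i/2}$ on $V_i$. The monodromy operator kills $V_1\oplus V_2$ and maps $V_0$ isomorphically to $V_2$. A map $V\to V(1)$ which commutes with Frobenius kills $V_0\oplus V_1$ and sends $V_2$ into $V_0(1)$. If it also commutes with monodromy, its image is killed by monodromy and so is zero. The characteristic polynomials on the $V_i$ are independent of $p$. Hence the same argument works modulo $p$, provided $p$ divides neither the relevant resultants nor the order of the component group. $\square$

\medskip
The numbers $\alpha_v^2,\alpha_v\beta_v,\beta_v^2$ have complex absolute value $p$. Together with the lemma, this shows that
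\[c_0=\sum_{v\in S}\len H^0(G_v,\g(1)\otimes\Q_p/\Z_p)+\sum_{v|p}\len H^0(G_v,\mathrm{Sym}^2T_v^{\mathrm{et}}\otimes\Q_p/\Z_p)\]
is finite. For fixed $S$ it vanishes at all but finitely many of the good $p$ which satisfy
\begin{equation}\label{gen}
(\alpha_v^2-1)(\beta_v^2-1)(\alpha_v\beta_v-1)\not\equiv0\bmod\varpi\quad\text{for all }v|p.
\end{equation}

\textbf{Lemma 2.1.3.} \emph{Outside a set of density zero, every prime which splits completely in $L$ is good and satisfies (\ref{gen}).}

\emph{Proof.} (Compare \cite[Lemma 9.2.5]{BCGP}.) By Serre's theorems \cite{Ser1,Ser2}, the image of $G_L$ on $A[p]$ is $\mathcal G_p$ for almost all $p$, and the $\ell$-adic monodromy group is the corresponding algebraic group. At a place $v$ of degree one, write the Frobenius polynomial as $X^4-aX^3+bX^2-paX+p^2$. We must show that for $v$ outside a set of density zero, $p$ divides none of
\[b,\qquad a^2-4b,\qquad b-1,\qquad1+a+b,\qquad 1-a+b.\]
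Each has absolute value at most $40p$. So if one is divisible by $p$, it equals $j\nu(\Frob_v)$ for an integer $|j|\leq40$, where $\nu$ is the multiplier.

None of these finitely many equations holds on a whole component of the monodromy group. For the last three expressions, scale by the center. For the first two, use elements with multiplier one. On the identity component, eigenvalues $x^{\pm1},y^{\pm1}$ give $b=2+st$ and $a^2-4b=(s-t)^2-8$, where $s=x+x^{-1}$ and $t=y+y^{-1}$. If there is a second component, it has elements with eigenvalues $\pm x^{\pm1}$, and these give $a=0$ and $b=-x^2-x^{-2}$. In both cases $b$ and $a^2-4b$ are nonconstant. The lemma now follows from the Chebotarev density theorem. $\square$

\subsection{A counting theorem}

A \emph{Taylor--Wiles set of level $n$} is a finite set $Q$ of places outside $S$ such that each $v\in Q$ has $\Nv\equiv1\bmod p^n$ and $\Frob_v$ has four distinct eigenvalues on $A[p]$.

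\medskip
\textbf{Lemma 2.2.1.} \emph{There is an integer $q\geq d$ such that for every $n$ there is a Taylor--Wiles set $Q_n$ of level $n$ and size $q$ with}
\[\len\Sel_{m,Q_n}\leq(2q-d)m+c_0\quad\text{\emph{for all }}m\leq n.\]

\emph{Proof.} Write $\overline\g=\mathfrak{sp}(A[p])$ and $\mathcal H=\mathcal G_p\cap\mathrm{Sp}_4(\F_p)$. The group $\mathcal H$ has no quotient of order $p$, so it is the image of $G_{L(\zeta_{p^n})}$.

We claim that some $\gamma\in\mathcal H$ with distinct eigenvalues fixes a nonzero vector in every nonzero $\mathcal H$-submodule of $\overline\g$. If $\mathcal H=\mathrm{Sp}_4(\F_p)$, then $\overline\g$ is irreducible and an element of order $p^2+1$ will do. Otherwise $\mathcal H=\mathrm{SL}_2(\F_p)\wr\Z/2$, and $\overline\g$ is the sum of the irreducible module $\mathrm{Ind}\,\mathfrak{sl}_2$ and an irreducible module of dimension four. Take $\gamma$ to be $(g,1)$ times the swap, with $g$ of order $p+1$. Its eigenvalues are distinct, so it fixes a plane in $\overline\g$. It fixes exactly a line in $\mathrm{Ind}\,\mathfrak{sl}_2$, hence also a line in the other summand. This proves the claim.

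Let $\Sigma$ be the finite group of classes in $H^1(L,\overline\g(1))$ which are unramified outside $S$ and $p$, and let $c\in\Sigma$ be nonzero. Put $L_n=L(A[p],\zeta_{p^n})$. An element of $\mathrm{Gal}(L_n/L)$ acting on $A[p]$ as the scalar $2$ is central and acts on $\overline\g(1)$ as $4\neq1$. So $H^1(L_n/L,\overline\g(1))=0$, and $c(G_{L_n})$ is a nonzero $\mathcal H$-submodule. By the claim it is not contained in $(\gamma-1)\overline\g$. Hence some lift $\sigma\in G_{L(\zeta_{p^n})}$ of $\gamma$ has $c(\sigma)\notin(\gamma-1)\overline\g$. By Chebotarev, for $q=\max(d,\dim\Sigma)$ we can choose $Q_n$ so that $\Sigma$ injects into $\bigoplus_{v\in Q_n}H^1(G_v,\overline\g(1))$.

For $v\in Q_n$ and $m\le n$, the $G_v$-module $\g_m(1)$ is the sum of a trivial module $\cO_m^2$ and a module with no cohomology. Therefore $H^1(G_v,\g_m(1)[\varpi])$ injects into $H^1(G_v,\g_m(1))$. Since $H^0(L,\overline\g(1))=0$, the $\varpi$-torsion in the dual Selmer group of $\Sel_{m,Q_n}$ comes from classes in $\Sigma\otimes k$ which vanish at $Q_n$. So the dual Selmer group is zero.

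By the Greenberg--Wiles formula, $\len\Sel_{m,Q_n}$ is now the sum over $v$ of the length of the local condition minus $\len H^0(G_v,\g_m)$. A real place contributes $-4m$, a place in $Q_n$ contributes $2m$, and a place in $S$ contributes $\len H^0(G_v,\g_m(1))$. For $v|p$ we use the exact sequence
\[0\to H^0(\fu_{v,m})\to H^0(\g_m)\to H^0((\g/\fu_v)_m)\to H^1(\fu_{v,m})\to\mathcal L_{v,m}\to H^1_{\mathrm{ur}}((\g/\fu_v)_m).\]
Its third and last terms have the same length. So the contribution of $v$ is at most
\[\len H^1(\fu_{v,m})-\len H^0(\fu_{v,m})=3m+\len H^0(G_v,\mathrm{Sym}^2T^{\mathrm{et}}_{v,m}).\]
Summing over $v$ gives the bound. $\square$

\medskip
\textbf{Theorem 2.2.2.} \emph{Let $s\geq0$ be an integer. Suppose that for each $n>s$ we are given an integer $m$ with $n-s\leq m\leq n$, a submodule $\fh_0\subset\cO_n^{2q}$, and classes $c_\eta\in\Sel_{m,Q_n}$ indexed by $\eta\in\fh_0$, with the following properties:}
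\begin{description}
\item[i.] \emph{$\len\fh_0\geq(2q-d)n$.}
\item[ii.] \emph{The restrictions of $c_\eta$ to the inertia groups at $Q_n$ determine $p^s\eta$.}
\end{description}
\emph{Then $H^1_{\mathrm f}(L,\g[1/p])=0$. If $s=c_0=0$, then $\Sel_{1,\emptyset}=0$.}

\emph{Proof.} By ii., the group $\Sel_{m,Q_n}/\Sel_{m,\emptyset}$ has at least as many elements as $p^s\fh_0$. By i., its length is at least $(2q-d)n-2qs$. Lemma 2.2.1 then gives
\[\len\Sel_{m,\emptyset}\leq c_0+2qs.\]
This proves the last assertion, and it holds for arbitrarily large $m$.

For $v|p$, the crystalline representation $(\g/\fu_v)[1/p]$ has $D_{\mathrm{dR}}=\mathrm{Fil}^0$. So its $H^1_{\mathrm f}$ has the same dimension as its $H^0$, and consists of the unramified classes. Thus a nonzero class in $H^1_{\mathrm f}(L,\g[1/p])$ has a multiple which comes from a non-torsion class $c\in H^1(L,\g)$ whose reductions lie in $\Sel_{m,\emptyset}$ for every $m$. These reductions generate modules of unbounded length, which is a contradiction. $\square$

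\section{Deforming modular forms}

\subsection{Hilbert--Siegel modular forms}

We keep the notation of \S2, assume $d\geq2$, and identify $\overline\Q_p$ with $\C$. Let $G=\mathrm{Res}_{L/\Q}\GSp_4$, with center $Z$, diagonal torus $H$, Weyl group $W$ and multiplier $\nu$. Let $K\subset G(\A_f)$ be a neat principal congruence subgroup of level prime to $p$, and suppose $S$ contains the places dividing the level.

For a Taylor--Wiles set $Q$ of level $n$ and size $q$, let $K_0\subset K$ be Iwahori at the places of $Q$. Let $K_1$ be the kernel of
\[K_0\to\Delta=\prod_{v\in Q}(H/Z)(\cO_L/v)\otimes\Z/p^n\simeq(\Z/p^n)^{2q}.\]
Let $X_1\to X_0\to X$ be the smooth models over $\cO$ of the open Shimura varieties of levels $K_1,K_0,K$ \cite[\S3]{BCGP}. These maps and the prime-to-$p$ Hecke correspondences are finite \'etale, and $X_1\to X_0$ is a $\Delta$-torsor. Each geometric component is the quotient of a component of a PEL moduli space by a finite group of units modulo squares. For our levels this is a $2$-group, so results on PEL spaces carry over.

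Let $\omega$ be the determinant of the Hodge bundle, and for even $\kappa$ write $\omega^\kappa_n=\omega^\kappa\otimes\cO_n$. We normalize the Hecke action so that sections of $\omega^\kappa$ over $\C$ are holomorphic automorphic forms with central character of finite order, with $G(\A_f)$ acting by right translation. Put $M_\kappa=H^0(X_1,\omega^\kappa)$. We need the following standard facts.

\smallskip
\emph{(a) Finiteness.} The boundary of the minimal compactification has codimension $2d\geq4$. So for $i\leq2$ the group $H^i(X,\omega^\kappa)$ is also the cohomology of a toroidal compactification \cite{Lan2}, and in particular it is finitely generated. The same holds for $X_0$ and $X_1$, and for a model of $X$ over a ring $\Z[1/N]$.

\smallskip
\emph{(b) Lifting.} The minimal compactification has normal special fiber \cite[Proposition 7.2.4.3]{Lan1}, and $\omega$ is ample on it. Hence $H^0(X_1,\omega_n^\kappa)=M_\kappa/p^n$ for large $\kappa$.

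\smallskip
\emph{(c) Fourier coefficients.} A form $\varphi$ and an element $g\in G(\A_f)$ define a classical form, with Fourier coefficients $a(\xi,g;\varphi)$ indexed by symmetric $2\times2$ matrices $\xi$ over $L$. By the \emph{expansion} of $\varphi$ we mean the family of these coefficients with $g\in G(\A_f^p)$. A form of level prime to $p$ is integral, or zero modulo $p^n$, exactly when its expansion is. If $(p-1)p^{n-1}$ divides $w$, a power of the Hasse invariant lifts to a section $h$ of $\omega_n^w$ whose expansion is $1$ at every $g$. Multiplication by $h$ commutes with the prime-to-$p$ Hecke operators.

\smallskip
\emph{(d) Hecke operators.} In weight $\kappa$, let $T_v$ be $\Nv^{\kappa-3}$ times the spherical double coset of $\mathrm{diag}(\varpi_v,\varpi_v,1,1)$. For $v|p$, let $U_v$ be $p^{\kappa-3}$ times the corresponding Iwahori double coset. On expansions, $U_v$ replaces the coefficient at an integral $\xi$ by $u^\kappa$ times another coefficient, where $u\in\Z_p^\times$, and neither $u$ nor the new index depends on $\kappa$. The usual coset decomposition gives $T_v=U_v+p^{\kappa-2}U_v'+p^{2\kappa-3}U''_v$, where $U_v'$ and $U''_v$ preserve integral expansions. Thus if $\kappa=2+w$ with $w\geq n$ as in (c), then $T_v$ preserves $M_\kappa$, and modulo $p^n$ it acts on expansions as the weight two operator $U_v$.

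\smallskip
\emph{(e) Galois representations.} Let $\kappa\geq4$. A system of spherical eigenvalues in $M_\kappa\otimes\overline\Q_p$ whose central character $\zeta$ has odd order has a semisimple four-dimensional representation $\rho'$ with $\tr\rho'(\Frob_v)=T_v$. (Twist to make $\zeta$ trivial.) If the system occurs in the quotient by the cusp forms, then $\rho'$ is reducible, since by the Siegel operator it comes from a Hilbert modular form. It is also reducible for a cuspidal representation which is not of general type \cite[Lemma 2.9.1]{BCGP}. For $\pi'$ cuspidal of general type, \cite[Theorem 2.7.1]{BCGP} gives the following. We have $\rho'\simeq\rho'^\vee\otimes\zeta\cyc^{2\kappa-3}$. The representation $\rho'$ is de Rham with Hodge--Tate weights $0,\kappa-2,\kappa-1,2\kappa-3$. It satisfies local-global compatibility up to semisimplification at every finite place, including those above $p$.

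\subsection{The form attached to $A$}

From now until \S3.5 we assume that $A$ is \emph{modular over $L$}. This means that there is a cuspidal representation $\pi$ of $G(\A)$ of general type, holomorphic of weight two and with trivial central character, whose Hecke polynomials are the Frobenius polynomials of $A$ at almost all places.

Let $v$ be any place of good reduction. By \cite[Theorem 2.7.2]{BCGP}, applied at a prime not below $v$, the semisimplified parameter of $\pi_v$ is that of $A$. By purity, $\pi_v$ is then an irreducible unramified principal series. So we may choose $K$ with $\pi^K\neq0$. We enlarge $\cO$ as needed, independently of $n$.

\medskip
\textbf{Proposition 3.1.} \emph{There are an integer $a\geq0$, a form $f\in H^0(X,\omega^2)$ in $\pi$ which is nonzero modulo $\varpi$, and a prime-to-$p$ Hecke operator $t$ with coefficients in $\cO$, such that $tf=p^af$, the center acts trivially on the image of $t$, and for every $n$}
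\[tH^0(X,\omega_n^2)\subset\cO_nf,\qquad\len tH^1(X,\omega^2_n)\leq dn.\]
\emph{For all but finitely many $p$ we may take $a=0$, with $f$ and $t$ independent of $p$.}

\emph{Proof.} By (a) and Su's theorem \cite{Su}, for $i=0,1$ the group $H^i(X_\C,\omega^2)$ is the $(\mathfrak p,K_\infty)$-cohomology of the space of automorphic forms. Since $\pi$ has general type, strong multiplicity one for isobaric representations of $\GL_4$ shows that only the cusp forms in the packet of $\pi$ share almost all its Hecke eigenvalues. Every member of this packet occurs with multiplicity one \cite{GT}.

At each real place the packet has two members, the holomorphic and the generic limit of discrete series. Their cohomology in weight two is one-dimensional, in degree $0$ and degree $1$ respectively; see \cite{BHR} and \cite[\S3.10]{BCGP}. By the K\"unneth formula, the generalized eigenspace of $\pi$ in $H^i(X_\C,\omega^2)$ is
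\[\bigoplus_{\pi_f'}\left(\pi_f'^{K}\right)^{\oplus\binom di},\]
where $\pi'_f$ runs over the finite parts of the members of the packet. The nonzero $\pi_f'^K$ are pairwise non-isomorphic simple modules for the prime-to-$p$ Hecke algebra.

The cohomology and the Hecke action are defined over $\overline\Q$. By the density theorem there is a Hecke operator $e$ over $\overline\Q$ which acts on $\pi_f^K$ as an idempotent of rank one and kills all the other summands of $H^0\oplus H^1$. We may assume that $e$ includes the average over the center, which acts through a finite group. Then $e$ is an idempotent of rank $1$ on $H^0$ and of rank $d$ on $H^1$. Let $f$ be a primitive vector in its image on $H^0$.

Choose $j$ such that $p^je$ is integral and $p^j$ kills the torsion in $H^1(X,\omega^2)$ and $H^2(X,\omega^2)$. Put $a=3j$ and $t=p^ae$. For $i=0,1$, every element of $p^jH^i(X,\omega_n^2)$ lifts to $H^i(X,\omega^2)$. So $tH^i(X,\omega^2_n)$ lies in the image of $p^j(p^je)H^i(X,\omega^2)$. This last module is contained in $\cO f$ if $i=0$, and is free of rank $d$ if $i=1$. By (a), we can take $j=0$ for almost all $p$. $\square$

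\medskip
We enlarge $S$ so that it contains the support of $t$. Let $x=(x_v)_{v|p}$ be either $(\alpha_v)$ or $(\beta_v)$. The Frobenius polynomial $P_v$ of $A$ has the four distinct roots $\alpha_v,\beta_v,p/\alpha_v,p/\beta_v$, and $x_v$ is a simple root modulo $\varpi$. We have $P_v(U_v)f=0$. Put
\[E_{v}(X)=\prod_{P_v(\gamma)=0,\ \gamma\neq x_v}\frac{X-\gamma}{x_v-\gamma}\in\cO[X],\qquad f_x=\prod_{v|p}E_{v}(U_v)f.\]
Fix also a nonzero Fourier coefficient $a(\xi_0,g_0;f)$. Since $f$ is cuspidal, $L'=L(\sqrt{-\det\xi_0})$ is a CM field.

\medskip
\textbf{Proposition 3.2.} \emph{There is an integer $b\geq0$ such that, for both choices of $x$, some coefficient in the expansion of $f_x$ divides $p^b$. We may take $b=0$ for all but finitely many of the good $p$ which satisfy (\ref{gen}) and for which every $v|p$ is inert in $L'$.}

\emph{Proof.} Since $\pi_v$ is an irreducible principal series, its spherical vector generates the Iwahori-fixed vectors under the commutative Bernstein subalgebra. This subalgebra contains $U_v$, and $x_v$ is an eigenvalue of $U_v$. So $E_{v}(U_v)$ does not kill the spherical vector, and $f_x\neq0$. By weak approximation its expansion is nonzero. This proves the first claim.

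For almost all $p$ we may take $g_0\in G(\A_f^p)$, the matrix $\xi_0$ is unimodular at $p$, and $a(\xi_0,g_0;f)$ is a unit. Suppose $v$ is inert in $L'$, and let $\varphi$ be a weight two form in $\pi$ which is spherical at $v$. The formula of Andrianov and Sugano \cite{And,Sug} reads
\[\sum_{j\geq0}a(\xi_0,g_0;U_v^j\varphi)X^j=\frac{1-X^2}{\prod_{P_v(\gamma)=0}(1-\gamma X)}\,a(\xi_0,g_0;\varphi).\]
Taking partial fractions, one place at a time, we find
\[a(\xi_0,g_0;f_x)=a(\xi_0,g_0;f)\prod_{v|p}\frac{1-x_v^{-2}}{\prod_{\gamma\neq x_v}(1-\gamma/x_v)}.\]
This is a unit when (\ref{gen}) holds. $\square$

\subsection{First-order deformations}

Put $s=2a+2b$, fix $n>s$, and take $Q=Q_n$. Let $\lambda_1,\dots,\lambda_4$ be the conjugates of the cocharacter $z\mapsto\mathrm{diag}(z,z,1,1)$, numbered so that $\lambda_1+\lambda_4=\lambda_2+\lambda_3$ is central. They generate the cocharacter lattice $\Lambda$ of the diagonal torus of $\GSp_4$.

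Let $v\in Q$. Since $\Nv=1$ in $\cO_n$, the Iwahori--Hecke algebra at $v$ over $\cO_n$ is the group algebra of $\Lambda\rtimes W$. Number the eigenvalues $\gamma_{v,i}\in\cO_n$ of $\Frob_v$ on $T_n$ so that $\gamma_{v,1}\gamma_{v,4}=\gamma_{v,2}\gamma_{v,3}=1$. Let $y:\Lambda^Q\to k^\times$ send $\lambda_i$, in the factor at $v$, to $\gamma_{v,i}\bmod\varpi$. Its stabilizer in $W^Q$ is trivial. A subscript $y$ will denote the generalized eigenspace.

As $p\nmid|W|$, the $W^Q$-invariants of $H^i(X_0,\omega_n^2)$ are $H^i(X,\omega^2_n)$. The translates of the $y$-eigenspace under $W^Q$ are independent. So for $i=0,1$, summing over $W^Q$ gives an injection
\[\Sigma_W:H^i(X_0,\omega_n^2)_y\hookrightarrow H^i(X,\omega_n^2),\]
which commutes with the Hecke operators away from $Q$.

Let $f_Q$ be the $y$-component of $f$. At each $v\in Q$ the polynomial $\prod_i(X-\lambda_i)$ has central coefficients, and it acts on $f$ as $\prod_i(X-\gamma_{v,i})$. The $\gamma_{v,i}$ are distinct modulo $\varpi$, and $\lambda_1+\lambda_4$ acts trivially. It follows that $\Sigma_Wf_Q=f$ and that $\lambda_i$ acts on $f_Q$ as $\gamma_{v,i}$. Proposition 3.1 now gives
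\begin{equation}\label{tbound}
tH^0(X_0,\omega_n^2)_y\subset\cO_nf_Q\simeq\cO_n,\qquad\len tH^1(X_0,\omega_n^2)_y\leq dn.
\end{equation}

Let $\mathcal T$ be the commutative $\cO$-algebra of Hecke operators at level $K_1$ generated by three families: the spherical operators away from $S$, $Q$ and $p$; the central operators; and the double cosets $[\mu]$ of dominant elements $\mu\in H(L_v)$ for $v\in Q$. The last family includes the diamond operators $\langle\delta\rangle$ for $\delta\in\Delta$. The algebra $\mathcal T$ commutes with $t$, and it acts on $f_Q$ through a homomorphism $\theta:\mathcal T\to\cO_n$.

\medskip
\textbf{Proposition 3.3.} \emph{There is a submodule $\fh_0\subset\mathrm{Hom}(\Delta,\cO_n)$ of length at least $(2q-d)n$ with the following property. For each $\eta\in\fh_0$ there are a form $f_\eta\in H^0(X_1,\omega_n^2)$ and a $\theta$-derivation $D_\eta:\mathcal T\to\cO_n$ such that}
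\[uf_\eta=\theta(u)f_\eta+D_\eta(u)f_Q\qquad(u\in\mathcal T).\]
\emph{Moreover $D_\eta(\langle\delta\rangle)=p^{2a}\eta(\delta)$, and $D_\eta$ kills the central operators.}

\emph{Proof.} For $\eta\in\mathrm{Hom}(\Delta,\cO_n)$, let $\mathcal E_\eta$ be the sheaf on $X_0$ of pairs $(\varphi_0,\varphi_1)$ of sections of $\omega^2_n$ on $X_1$ with
\[\langle\delta\rangle\varphi_0=\varphi_0,\qquad\langle\delta\rangle\varphi_1=\varphi_1+\eta(\delta)\varphi_0.\]
Since $X_1\to X_0$ is a $\Delta$-torsor, there is an exact sequence $0\to\omega_n^2\to\mathcal E_\eta\to\omega_n^2\to0$. The two pullbacks of the torsor to each Hecke correspondence in question are canonically identified. (At $Q$ this holds because $H$ is commutative.) So $\mathcal T$ and $t$ act on the long exact sequence. The connecting map $\partial_\eta$ is cup product with the class of $\eta$, and is therefore linear in $\eta$.

Let $\fh_0$ be the kernel of
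\[\eta\mapsto t\,\partial_\eta f_Q\in tH^1(X_0,\omega^2_n)_y.\]
It has the required length by (\ref{tbound}). If $\eta\in\fh_0$, then $\partial_\eta(p^af_Q)=\partial_\eta(tf_Q)=0$. So there is a section $(p^af_Q,\varphi)$ in $H^0(X_0,\mathcal E_\eta)_y$. Put $f_\eta=t\varphi$.

For $u\in\mathcal T$, the form $(u-\theta(u))\varphi$ is $\Delta$-invariant, so it lies in $H^0(X_0,\omega_n^2)_y$. By (\ref{tbound}), $(u-\theta(u))f_\eta=D_\eta(u)f_Q$ for a unique $D_\eta(u)\in\cO_n$. Applying two operators in turn shows that $D_\eta$ is a derivation. Finally $(\langle\delta\rangle-1)f_\eta=p^a\eta(\delta)\,tf_Q=p^{2a}\eta(\delta)f_Q$, and the center acts trivially on the image of $t$. $\square$

\subsection{Selmer classes}

Put $m=n-2b$. For $\eta\in\fh_0$, let $\theta_\eta=\theta+\epsilon D_\eta:\mathcal T\to\cO_m[\epsilon]$.

\medskip
\textbf{Proposition 3.4.} \emph{For each $\eta\in\fh_0$ there is a class $c_\eta\in\Sel_{m,Q}$ whose restrictions to the inertia groups at $Q$ determine $p^s\eta$.}

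\emph{Proof.} Choose $h$ as in (c), of weight $w$ so large that (b) and (d) apply to $\kappa=2+w$. Fix one of the two choices of $x$. Let $e_x$ be the projector of $M_\kappa$ onto its localization at the maximal ideal defined by $\theta\bmod\varpi$ and by $T_v-x_v$ for $v|p$. Let $\T_x$ be the image of $\mathcal T$ in $\mathrm{End}(e_xM_\kappa)$.

\smallskip
\emph{Step 1: $\theta_\eta$ factors through $\T_x$.} By (c) and (d), $P_v(T_v)$ kills $hf$ for $v|p$, and so it kills $hf_Q$. Therefore $e_xhf_Q=\prod_vE_v(T_v)hf_Q$. Applying $\Sigma_W$ gives $\prod_vE_v(T_v)hf$, whose expansion is that of $f_x$ modulo $p^n$. By Proposition 3.2, the annihilator of $e_xhf_Q$ is contained in $p^{n-b}\cO_n$.

Now suppose $u\in\mathcal T$ kills $e_xM_\kappa$. Then
\[\theta(u)\,e_xhf_Q=0,\qquad\theta(u)\,e_xhf_\eta+D_\eta(u)\,e_xhf_Q=0.\]
The first equation gives $p^b\theta(u)=0$. Multiplying the second by $p^b$ then gives $p^{2b}D_\eta(u)=0$. So $\theta_\eta(u)=0$.

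\smallskip
\emph{Step 2: the class.} Since $A[p]$ is absolutely irreducible, (e) shows that $e_xM_\kappa\otimes\overline\Q_p$ consists of cusp forms of general type. Their central characters have $p$-power order. The spherical operators act semisimply on these forms. So do the operators at $Q$: they act invertibly, hence through a Jacquet module, and there a regular character of $H(L_v)$ has multiplicity at most one. Thus $\T_x$ is reduced and $\cO$-flat.

By \cite{Car}, the representations in (e) assemble to $\rho_x:G_L\to\GL_4(\T_x)$, unramified outside $S$, $Q$ and $p$. Put $\rho_\eta=\theta_\eta\circ\rho_x$. Its Frobenius traces are the $\theta_\eta(T_v)$. By \cite{Car} again, \emph{$\rho_\eta$ is independent of $x$} up to isomorphism, and its reduction modulo $\epsilon$ is $T_m$. Write $\rho_\eta=(1+\epsilon c_\eta)\rho$.

We have $\cyc^{2\kappa-3}\equiv\cyc\bmod p^n$, and $\theta_\eta$ is trivial on the center. So $\rho_\eta\simeq\rho_\eta^\vee(1)$. By Schur's lemma, the class of $c_\eta$ is fixed by the involution of $\mathrm{End}(T_m)$ whose fixed space is $\g_m$. As $p$ is odd, we may take $c_\eta$ to have values in $\g_m$.

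\smallskip
\emph{Step 3: the places above $p$.} Let $v|p$. Since $p\geq5$, we can choose a Frobenius lift $\sigma\in G_v$ with $\cyc(\sigma)$ different from $\alpha_v^2,\alpha_v\beta_v,\beta_v^2$ modulo $\varpi$. Then $x_v$ is a simple eigenvalue of $\sigma$ on $T/\varpi$. By Hensel's lemma there is a $\sigma$-stable decomposition $\T_x^4=M'\oplus M''$, in which $M'$ has rank one and lifts this eigenspace.

Let $\rho'$ belong to an eigenform in $e_xM_\kappa\otimes\overline\Q_p$. The eigenvalue of $T_v$ is the sum of the four Frobenius eigenvalues on $D_{\mathrm{st}}(\rho'^\vee|_{G_v})$, and it is a unit congruent to $x_v$. Only one Hodge--Tate weight is zero. So by weak admissibility exactly one of the four is a unit, and its eigenline is a weakly admissible submodule. Hence $\rho'|_{G_v}$ has an unramified quotient of rank one on which $\sigma$ is congruent to $x_v$. Its kernel must be the specialization of $M''$.

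As $\T_x$ is reduced and flat, $M''$ is $G_v$-stable and $\T_x^4/M''$ is unramified. Now use both choices of $x$. We find that $\rho_\eta|_{G_v}$ has two free unramified quotients of rank one, with residual Frobenius eigenvalues $\alpha_v$ and $\beta_v$. These are distinct, so $\rho_\eta$ maps onto the direct sum. By Lemma 2.1.1, $c_\eta\in\Sel_{m,Q}$.

\smallskip
\emph{Step 4: the places in $Q$.} Let $v\in Q$. The operators $[\mu]$ are units in $\T_x$, so they extend to a character $\psi:H(L_v)\to\T_x^\times$. Each eigenform is, at $v$, a constituent of the principal series given by the specialization of $\psi$. By (e), the trace of $\rho_x$ on the Weil group is therefore $\sum_i\psi_i$, where $\psi_i$ corresponds under class field theory to $\psi\circ\lambda_i$ times an integral power of the norm character. The norm character is trivial modulo $p^n$.

Let $\sigma$ be a Frobenius lift, and let $\tau\in I_v$ have image $z\in\cO_{L_v}^\times$. Comparing the traces of $\rho_\eta(\tau\sigma^j)$ and $\rho_\eta(\sigma^j)$ gives
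\[\tr\left(c_\eta(\tau)\rho(\sigma)^j\right)=p^{2a}\sum_{i=1}^4\gamma_{v,i}^j\,\eta(\lambda_i(z))\quad\text{in }\cO_m\]
for all $j$. The Vandermonde determinant of the $\gamma_{v,i}$ is a unit, and the elements $\lambda_i(z)$ generate $\Delta$ as $v$, $i$ and $z$ vary. So the restrictions of $c_\eta$ to inertia determine $p^{2a}\eta$ modulo $p^m$. This is the same as determining $p^s\eta$. $\square$

\subsection{Proofs of the theorems}

\emph{Proof of Theorem 1.2.} Let $p$ be good for $A$. We may first replace $F_0$ by a totally real quadratic extension in which $p$ splits completely and which is linearly disjoint from $F_0(A[p])$. So we assume $F_0\neq\Q$.

In the terminology of \cite[\S9.2]{BCGP}, $A$ is challenging and $p$ is a good prime; the groups $\mathcal G_p$ are vast and tidy by \cite[\S7.5]{BCGP}. The proof of \cite[Theorem 9.2.8]{BCGP}, carried out with this $p$, gives a finite totally real Galois extension $L/F_0$ with three properties: $A$ is modular over $L$, the prime $p$ splits completely in $L$, and $L$ is linearly disjoint from $F_0(A[p])$. Then $A_L$ is general and $p$ is good for it. Propositions 3.3 and 3.4 verify the hypotheses of Theorem 2.2.2, so $H^1_{\mathrm f}(L,\mathrm{ad}^0V_pA)=0$. Restriction to $L$ is injective, and part i.\ follows.

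For part ii., fix one such $L$, together with $\pi$, $K$, $f$, $t$ and $L'$. Fix a set of places of $L$ which contains those above the given $S$ and those required in \S3.2. Now let $p$ vary over the primes whose Frobenius in the Galois closure of $L'$ is complex conjugation. These have positive density, they split completely in $L$, and every place of $L$ above them is inert in $L'$. By Lemma 2.1.3, after discarding a set of density zero they are good for $A_L$ and satisfy (\ref{gen}). After discarding finitely many more, $a=b=c_0=0$.

For the remaining $p$, Theorem 2.2.2 gives $\Sel_{1,\emptyset}=0$. Since $H^0(L,\g_1)=0$, restriction of classes from $F_0$ to $L$ is injective. By Lemma 2.1.1, the reduced tangent space of the deformation ring in ii.\ is zero. So this ring is a quotient of $\Z_p$. It has the $\Z_p$-point $T_pA$, and hence it is $\Z_p$. $\square$

\medskip
\emph{Proof of Theorem 1.1.} Take $A=\mathrm{Res}_{F/F_0}E$. Then $\mathrm{Ind}_F^{F_0}\mathrm{ad}^0T_pE$ is a direct summand of $\mathfrak{sp}(T_pA)$, so i.\ follows from Shapiro's lemma.

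An ordinary deformation of $E[p]$ to $\F_p[\epsilon]$ with cyclotomic determinant induces an ordinary symplectic deformation of $A[p]$. If the first is unramified outside $S$ and $p$, the second is unramified outside $p$ and a fixed finite set. If the second is trivial, then so is the first, by Shapiro's lemma again. This proves ii.

Finally, suppose $E$ is modular. For all but finitely many $p$, the cohomology $H^*(Y,\Z_p)$ is torsion-free, the eigenvalues of $E$ are congruent to no other system of eigenvalues in it, and $T_pE$ is a minimal deformation of $E[p]$. For such $p$ we have $\T_\m=\Z_p$, each $H^i(Y,\Z_p)_\m$ is free over $\T_\m$, and $T_pE$ defines a surjection $\phi_\m$. The ring $R^{\min}_{E[p]}$ is a quotient of $R_{S,p}$, which is $\Z_p$ for the primes in ii. So $\phi_\m$ is an isomorphism. $\square$

\end{document}
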